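\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{QU}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\bP{\mathbb{P}}\def\bQ{\mathbb{Q}}\def\bZ{\mathbb{Z}}\def\bC{\mathbb{C}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}\def\fm{\mathfrak{m}}
\DeclareMathOperator{\irr}{irr}\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
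\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Kum}{Kum}

\title{On the degree of irrationality of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bounding the degree of irrationality of varieties with trivial canonical bundle forces them to lie in finitely many families. In every dimension this holds for Calabi--Yau and hyperk\"ahler manifolds of Picard number one with no automorphism of age one, and the last hypothesis cannot be dropped. For $K3$ surfaces and Calabi--Yau threefolds of arbitrary Picard number it holds up to covers of bounded degree, which characterizes the collections with bounded degree of irrationality. The proofs compare jets along the diagonal with jets along a correspondence, and use the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

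The \emph{degree of irrationality} $\irr(X)$ of a complex projective variety $X$ is the smallest index of a purely transcendental subfield of $\bC(X)$. Most lower bounds for it come from holomorphic forms or from positivity of the canonical bundle. When $K_X$ is trivial, these tools do not distinguish between polarizations of small and of large degree.

Bastianelli, De Poi, Ein, Lazarsfeld and Ullery nevertheless conjectured that the degree of irrationality of a very general $K3$ surface $S_g$ of genus $g$ is unbounded (\cite[Conjecture 4.2]{BDELU}). Stapleton \cite{Sta} proved that $\irr(S_g)=O(\sqrt g)$. Moretti \cite{Mor} and Moretti--Rojas \cite{MR} analysed the maps defined by the primitive linear system. In particular \cite{MR} shows that $\irr(S_g)\leq4$ for $g\leq 14$, and asks whether the least degree of such maps tends to infinity. The survey \cite{CM} records no $K3$ surface with $\irr\geq4$, and the conjecture is still quoted as open in \cite{CLM}. For abelian surfaces its analogue is false: they all satisfy $\irr\leq4$ (\cite{Che,CS}).

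In this paper we prove a finiteness principle, valid in all dimensions, which contains the conjecture and accounts for the exception. Recall that if an automorphism of finite order has eigenvalues $e^{2\pi i a_1},\dots,e^{2\pi i a_n}$ at a fixed point, with $0\leq a_j<1$, then its \emph{age} there is $\sum a_j$.

\begin{thmIntr}\label{thmA}
For all $n,d$ there is a constant $C(n,d)$ with the following property. Let $X$ be a projective manifold of dimension $n$ with $K_X\sim0$ and $\NS(X)=\bZ\cdot L$, where $L$ is ample. Assume that either
\begin{enumerate}[{\rm (1)}]
\item $X$ is simply connected, and no automorphism of $X$ has age $1$ at a fixed point; or
\item $X$ is an abelian variety and $n\geq3$.
\end{enumerate}
If $\irr(X)\leq d$, then $L^n\leq C(n,d)$. In particular, such pairs $(X,L)$ form finitely many deformation families.
\end{thmIntr}

Whether strict Calabi--Yau manifolds of a given dimension $n\geq 3$ form finitely many families is a classical problem. For those in case (1), Theorem~\ref{thmA} makes it equivalent to the existence of a uniform bound for $\irr$.

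What lies behind Theorem~\ref{thmA} is a rigidity statement in which the target is arbitrary.

\begin{thmIntr}\label{thmB}
For all $n,d$ there is a constant $C(n,d)$ with the following property. Let $X$ be a simply connected projective manifold of dimension $n$ with $K_X\sim0$, $\Pic(X)=\bZ\cdot L$ and $L^n>C(n,d)$. Then:
\begin{enumerate}[{\rm (1)}]
\item Every dominant rational map $X\dashrightarrow Y$ of degree between $2$ and $d$ factors through the quotient of $X$ by a nontrivial automorphism.
\item Every rational fibration $X\dashrightarrow T$ with $0<\dim T<n$ has general fiber of general type and of canonical volume greater than $d$.
\end{enumerate}
\end{thmIntr}

For $K3$ surfaces, part (2) is due to Ein and Lazarsfeld \cite{EL}, who found the precise order of growth. In dimensions two and three we need no assumption on Picard numbers or automorphisms. By a \emph{$K$-trivial variety} we mean a projective variety with $\bQ$-factorial terminal singularities and $K\equiv0$.

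\begin{thmIntr}\label{thmC}
For every $d$ there is a birationally bounded set $\mathcal B_d$ of $K$-trivial varieties with the following property. Every projective $K3$ surface and every simply connected Calabi--Yau threefold with $\irr\leq d$ admits a dominant rational map of degree $\leq d$ to a member of $\mathcal B_d$.
\end{thmIntr}

Conversely, covers of bounded degree of a birationally bounded set have bounded $\irr$. So Theorem~\ref{thmC} describes exactly the collections of such varieties on which $\irr$ is bounded. Applied to the known infinite series of families, Theorem~\ref{thmA} gives:

\begin{corIntr}\label{corD}
In each of the following classes, $\irr(X)$ tends to infinity with the degree of the primitive polarization:
\begin{enumerate}[{\rm (1)}]
\item $K3$ surfaces of Picard number one;
\item abelian varieties of Picard number one and fixed dimension $n\geq3$;
\item very general polarized hyperk\"ahler manifolds of type $K3^{[k]}$, $\Kum_k$ with $k\geq4$, $\mathrm{OG}6$ or $\mathrm{OG}10$, for fixed $k$.
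\end{enumerate}
\end{corIntr}

Part (1) is the conjecture of \cite{BDELU}, and it answers the question of \cite{MR} recalled above. On the other hand, $\irr$ is \emph{bounded} on projective manifolds of type $\Kum_3$ (Remark~\ref{kum3}), so the hypothesis on ages in Theorem~\ref{thmA} is needed. Our constants are not explicit, and we obtain no rate of growth.

The proof has two steps. In the first, $X\dashrightarrow Y$ is a map of bounded degree with no intermediate field, and its Galois closure $Z$ is of general type. Ramification forces a component $\Gamma$ of $X\times_YX$ to meet the diagonal $\Delta$ in a large divisor. Hence a section on $X\times X$ that vanishes to high order along $\Delta$ also vanishes along $\Gamma$. If $K_Z$ had a large Seshadri constant, counting sections would then show that the pullback of $K_X$ is comparable to $K_Z$, up to a small error. This is absurd, since $K_X$ is not big. So the Seshadri constant is bounded, and this yields a rational fibration of $X$ with bounded fibers. In the second step we show that a fibration with bounded fibers of general type can be replaced by one with bounded fibers of larger dimension. For Picard number one, the process stops only when the fiber is $X$.

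The use of auxiliary sections of unbalanced bidegree on a product is borrowed from Diophantine approximation (see \cite{Voj}). Jets along the diagonal also appear in recent work of Xu \cite{Xu} on the Hodge numbers of Calabi--Yau manifolds. For fibered threefolds, Theorem~\ref{thmC} relies on a theorem of Engel, Filazzi, Greer, Mauri and Svaldi \cite{EFGMS}.

\medskip
\textbf{Structure of the paper.} Section~\ref{sec:prelim} collects the results that we quote, together with three lemmas. Sections~\ref{sec:maps} and~\ref{sec:fib} carry out the two steps. Section~\ref{sec:rank1} deduces Theorems~\ref{thmA} and~\ref{thmB} and Corollary~\ref{corD}, and section~\ref{sec:low} proves Theorem~\ref{thmC}. Some open problems are listed in section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$, except when we consider generic fibers, and we assume $n\geq2$. We write $D\preceq D'$ if $D'-D$ is pseudoeffective. Pullbacks are omitted when the map is clear. The letter $C$ denotes a constant which may change from line to line, and which depends only on the parameters in the statement being proved.

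\subsection{Fibrations and birational degree}
For a variety $V$ over a field $k$ of characteristic zero, let $\bd(V)$ be the least degree of a subvariety of a projective space over $k$ that is birational to $V$. By generic projection, $V$ is birational to a hypersurface of degree $\bd(V)$. Hence the canonical volume of a smooth model is at most $\bd(V)^{\dim V+1}$, and a set of complex $n$-folds is birationally bounded if and only if $\bd$ is bounded on it.

A \emph{fibration} is a dominant rational map $X\dashrightarrow T$ whose generic fiber $F$ is geometrically integral and of positive dimension. The base may be a point. The \emph{complexity} of the fibration is $\bd(F)$, computed over $\bC(T)$.

We will use the results of \cite{BCHM} freely, as well as the following facts.

\begin{enumerate}[{\rm (F1)}]
\item (Miyaoka \cite{Miy}.) Let $V$ be normal, projective and not uniruled, and let $H$ be ample. If $c$ is a curve cut out by general members of $|qH|$, with $q$ large and divisible, then $\Omega_V|_c$ is nef. We call $c$ a \emph{test curve}. Note that if $\cE$ is a nef bundle on a smooth curve, then every subsheaf of $\cE^{\otimes k}$ has slope at most $k\deg\cE$.
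\item (Siu, see \cite[Theorem 2.2.15]{Laz}.) If $A,B$ are nef divisors on an $n$-fold and $A$ is big, then $B\preceq n\frac{A^{n-1}\cdot B}{A^n}A$.
\item (Ein--K\"uchle--Lazarsfeld \cite[Theorem 3.1]{EKL}.) Let $Q$ be nef on a projective variety, and let $\alpha>0$. Assume that $Q^r\cdot W\geq(r\alpha)^r$ for all subvarieties $W$ of dimension $r\geq1$ not contained in a given countable union of proper closed subsets. Then the Seshadri constant satisfies $\varepsilon(Q,y)\geq\alpha$ for very general $y$.
\item (Hacon--McKernan, Takayama, Tsuji, see \cite{HM,Tak}.) There is $m_0(n)$ such that $|m_0K_Z|$ is birational for every smooth projective $n$-fold $Z$ of general type. Below any given bound, $\vol(K_Z)$ takes finitely many values.
\item (Birkar \cite{Bir}.) There is $m_1(n)$ such that, on every $\frac12$-lc Fano variety of dimension $\leq n$, the divisor $-m_1K$ is very ample of degree $\leq C(n)$.
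\item (Popa--Schnell \cite[Theorem 1.4]{PS}.) Let $g:W\to V$ be a morphism of projective varieties with $W$ smooth and $\dim V=t$, and let $h$ be very ample on $V$. Then $g_*\cO_W(j(K_W+(t+1)h))$ is globally generated for all $j\geq1$.
\item If $h$ is very ample on a normal variety and $D\geq 0$ is a Weil divisor of degree $\delta$, then $\delta h-D$ is linearly equivalent to an effective divisor (take general cones over the components of $D$).
\end{enumerate}
The last three hold over any field of characteristic zero.

The next lemma is well known; compare \cite{HMX}.

\begin{lem}\label{divisor}
Let $X$ be a $K$-trivial $n$-fold with $\bd(X)\leq b$. Then $X$ carries a big Weil divisor of volume $\leq C(n,b)$.
\end{lem}
\begin{proof}
Stratify and resolve the families of hypersurfaces of degree $\leq b$ in $\bP^{n+1}$. This gives finitely many smooth projective families $\cX\to S$ over connected bases, with relatively very ample divisors $\cH$, such that $X$ is birational to some $\cX_s$. Let $\mu:W\to X$ be a resolution dominating $\cX_s$, and put $H=\mu_*\cH_s$. Since $X$ is terminal, for $t\gg0$ the divisor $tK_W+\cH_s-\mu^*H$ is numerically equivalent to an effective $\mu$-exceptional divisor. Hence $\vol(H)=\vol(tK_{\cX_s}+\cH_s)$ for $t\gg0$. For each $t$ the right hand side is independent of $s$, by invariance of plurigenera \cite{Pau}. So $\vol(H)$ depends only on the family.
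\end{proof}

\subsection{Chains of curves}
We need a form of the product theorem of Nadel and Campana \cite{Nad,Cam}.

\begin{lem}\label{chains}
Let $X\subset\bP^N$ be an $n$-fold in which the union of the integral curves of degree $\leq c$ is dense. Then $X$ has a fibration of complexity $\leq(nc)^n$.
\end{lem}
\begin{proof}
There are a smooth projective family of connected curves $w:U\to V$ over a smooth variety and a dominant morphism $u:U\to X$, such that $u^*\cO(1)$ has degree between $1$ and $c$ on the fibers. Let $U^\circ$ be the open set where $u$ is smooth, and put $X^\circ=u(U^\circ)$. Say that $u(p)$ and $u(p')$ are \emph{linked} if $p,p'\in U^\circ$ and $w(p)=w(p')$. For $A\subset X^\circ$, let $A^+$ be the set of points linked to a point of $A$. The maps $u$ and $w$ are open on $U^\circ$, so $(\overline A)^+\subset\overline{A^+}$, with closures taken in $X^\circ$.

Let $A$ be closed and irreducible. Every component of $u^{-1}(A)\cap U^\circ$ dominates $A$. Hence $A^+$ is a finite union of irreducible sets whose closures contain $A$. Either $A^+=A$, or one of these closures is larger than $A$. Starting from a point $x$, in at most $n$ steps we reach a closed irreducible set $F_x=F_x^+$, in which the points joined to $x$ by at most $n$ links are dense. Thus $F_x$ is the closure of the class of $x$ for the equivalence relation generated by links. The $F_x$ therefore define a rational map from $X$ to its Hilbert scheme, which is a fibration onto its image with general fiber $F_x$.

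Fix $F=F_x$ and put $k=\dim F$. We have $u^{-1}(F)\cap U^\circ=w^{-1}(V_F)\cap U^\circ$ for a reduced locally closed set $V_F\subset V$. For $p$ in this set, $F$ is smooth at $u(p)$ if and only if $V_F$ is smooth at $w(p)$. The class of $x$ is dense in $F$, so it consists of smooth points of $F$.

Let $\phi\neq0$ be a section of $\cO(m)$ on the closure of $F$ in $\bP^N$. Let $u(p),u(p')$ be linked points of the class of $x$, and let $\mu$ be the order of $u^*\phi$ along the fiber $U_{w(p)}\subset w^{-1}(V_F)$. This fiber has trivial normal bundle. So the leading term of $u^*\phi$ along it is a nonzero tuple of sections of a line bundle of degree $\leq mc$, and
\[
\ord_{u(p)}\phi\leq\mu+mc\leq\ord_{u(p')}\phi+mc .
\]
It follows that $\ord_x\phi\leq nmc$. The space of such sections thus has dimension at most $\binom{nmc+k}{k}$, whence $\deg F\leq(nc)^k$.
\end{proof}

\subsection{Counting jets along the diagonal}
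The following estimate uses a flag valuation, as in \cite{LM}. The exact leading coefficient will matter.

\begin{lem}\label{count}
Let $X$ be a smooth projective $n$-fold which is not uniruled. Let $P$ be the pullback of an ample $\bQ$-divisor by a birational morphism $X\to X_P$ onto a normal variety, and assume $K_X\cdot P^{n-1}\leq P^n$. Then there is $q_0=q_0(X,P)$ such that, for all $b\geq0$:
\begin{enumerate}[{\rm (1)}]
\item If $B$ is a line bundle with $B\cdot P^{n-1}\leq bP^n$, and $U\subset H^0(S^k\Omega_X\otimes B)$ generates a subsheaf of rank $\rho$, then
\[
\dim U\leq\rho\,\frac{(b+k+q_0)^n}{n!}P^n .
\]
\item If $A,B$ are line bundles with $(A+B)\cdot P^{n-1}\leq bP^n$, then the sections of $A\boxtimes B$ vanishing to order $\geq\nu$ along the diagonal $\Delta$ form a subspace of codimension at most
\[
\binom{\nu+n-1}{n}\frac{(b+\nu+q_0)^n}{n!}P^n .
\]
\end{enumerate}
\end{lem}
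\begin{proof}
Take general $H_1,\dots,H_{n-1}\in|qP|$ cutting out a test curve $c$ of $X_P$, and a point $x\in c$. Given $0\neq\phi\in U$, divide by the largest possible power $a_1$ of the equation of $H_1$ and restrict to $H_1$. Continuing in this way, we get $a'=(a_1,\dots,a_{n-1})$ and a nonzero section of $S^k\Omega_X\otimes B(-q|a'|P)$ on $c$. Let $a_n$ be its order at $x$. By (F1),
\[
0\leq a_n\leq(b+k-q|a'|)\,q^{n-1}P^n .
\]
Since $q^nP^n\geq1$, the number of possible vectors $(a',a_n)$ is at most
\[
q^{n-1}P^n\sum_{a'}(b+k+q-q|a'|)_+\leq q^{n-1}P^n\int_{\mathbb R_{\geq0}^{n-1}}(b+k+nq-q|t|)_+\,dt=\frac{(b+k+nq)^n}{n!}P^n,
\]
where $|\cdot|$ is the sum of the coordinates.

Filter $U$ by the lexicographic order on these vectors. Taking leading coefficients embeds each graded piece in the fiber of $S^k\Omega_X$ at $x$. Sections with independent leading coefficients have nonzero wedge product, so each piece has dimension $\leq\rho$. This proves (1) with $q_0=nq$. Part (2) follows from (1), because $\cI_\Delta^k/\cI_\Delta^{k+1}=S^k\Omega_X$.
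\end{proof}

\section{Indecomposable maps}\label{sec:maps}

A dominant rational map of finite degree $\geq2$ is \emph{indecomposable} if the extension of function fields has no proper intermediate field. This section proves:

\begin{thm}\label{step1}
Let $X_0$ be a $K$-trivial $n$-fold, and let $X_0\dashrightarrow Y$ be an indecomposable map of degree $\leq d$ whose Galois closure is of general type. Then $X_0$ has a fibration of complexity $\leq C(n,d)$.
\end{thm}

Let $G$ be the Galois group, of order $N\leq d!$, and let $G_1$ be the subgroup fixing $\bC(X_0)$. The group $G$ acts on the canonical model $Z_c$ of the Galois closure. Put $Y_c=Z_c/G$, and let $Q$ be the ample $\bQ$-divisor on $Y_c$ whose pullback is $K_{Z_c}$. The main point is:

\begin{prop}\label{seshadri}
For very general $y\in Y_c$ we have $\varepsilon(Q,y)\leq C(n,d)$.
\end{prop}

To prove it we may assume $\varepsilon(Q,y)>1$. Fix a rational number $s\in(0,1]$ such that $M:=sQ$ has Seshadri constant $>1$ at a very general point. We must bound $s$ from below.

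\subsection{Choice of models}
First, choose $Y$ smooth and projective, dominating $Y_c$, and such that $X_0\dashrightarrow Y$ contracts no divisor. Next, choose a resolution $X\to X_0$ with a morphism $f:X\to Y$. The divisor $K_X+M$ is big and $M$ is semiample. By \cite{BCHM}, after blowing up $X$ we have $K_X+M\sim_\bQ P+E$, where $P$ is the pullback of an ample $\bQ$-divisor by a birational morphism $X\to X_P$, and $E\geq0$ is exceptional over $X_P$. Thus $(K_X+M)\cdot P^{n-1}=P^n$, and therefore
\begin{equation}\label{degrees}
K_X\cdot P^{n-1}\leq P^n,\qquad M\cdot P^{n-1}\leq P^n .
\end{equation}
In particular Lemma~\ref{count} applies.

Finally, choose a smooth projective $G$-equivariant model $Z$ of the Galois closure, with morphisms $Z\to Z_c$ and $p:Z\to X$. Let $p_1,p_2,\dots$ be the distinct maps $p\circ\sigma$, for $\sigma\in G$. The group $G$ permutes them faithfully and primitively. Fix an ample divisor $L$ on $X_0$, and put
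\[
P_l=p_l^*P,\qquad\gamma_l=(p_l^*L)^{n-1},\qquad\gamma=\sum_l\gamma_l,\qquad\kappa=K_Z\cdot\gamma>0 .
\]
Since $K_{X_0}\equiv0$, we have $p_l^*K_X\cdot\gamma_l=0$. Moreover $Q\preceq K_Z$ and $P_l\preceq p_l^*K_X+M\preceq 2K_Z$. Hence
\begin{equation}\label{basic}
M\cdot\gamma\leq s\kappa,\qquad P_l\cdot\gamma\leq2\kappa,\qquad P_l\cdot\gamma_l\leq M\cdot\gamma_l .
\end{equation}

\subsection{Comparing orders of vanishing}

\begin{lem}\label{fixed}
There are $i\neq j$ and a reduced divisor $D\subset Z$ such that $p_i|_D=p_j|_D$ and $D\cdot\gamma\geq\kappa/N$.
\end{lem}
\begin{proof}
We have $K_Y\cdot\gamma_l\leq p_l^*K_X\cdot\gamma_l=0$. So the ramification divisor $R$ of $Z\to Y$ satisfies $R\cdot\gamma\geq\kappa$. A prime divisor of $Z$ with nonzero degree on $\gamma$ is mapped onto a divisor of $X_0$ by some $p_l$, hence onto a divisor of $Y$. Its coefficient in $R$ is then the number of elements $\sigma\neq1$ that fix it pointwise. Therefore, for some $\sigma\neq1$, the divisorial part $D$ of the fixed locus of $\sigma$ has $D\cdot\gamma\geq\kappa/N$. Choose $i$ with $p_j:=p_i\circ\sigma\neq p_i$.
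\end{proof}

We fix these $i,j,D$, and let $\Gamma\subset X\times X$ be the image of $(p_i,p_j)$. It is a component of $X\times_YX$, different from $\Delta$, which dominates both factors.

\begin{lem}\label{orders}
Let $A,B$ be nef line bundles on $X$, and let $0\neq\phi\in H^0(A\boxtimes B)$. Then
\[
\ord_\Delta\phi\leq(N+1)\ord_\Gamma\phi+\frac N\kappa\,(p_i^*A+p_j^*B)\cdot\gamma .
\]
\end{lem}
\begin{proof}
Put $\mu=\ord_\Gamma\phi$ and $\nu=\ord_\Delta\phi$. We may assume $\nu>\mu$. The derivatives of $\phi$ of order $<\mu$ vanish on $\Gamma$. Hence its derivatives of order $\mu$ in the second variable define a section
\[
\phi'\in H^0\big(Z,\;p_i^*A\otimes p_j^*(B\otimes S^\mu\Omega_X)\big).
\]
It is nonzero, because at a general point $\Gamma$ is transverse to the fibers of the first projection. These derivatives lie in $\cI_\Delta^{\nu-\mu}$ and $D$ maps into $\Delta$, so $\phi'$ vanishes on $(\nu-\mu)D$. Using $p_j^*\Omega_X\subset\Omega_Z$, we get a nonzero map
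\[
\cO_Z\big((\nu-\mu)D-p_i^*A-p_j^*B\big)\longrightarrow\Omega_Z^{\otimes\mu}.
\]
A multiple of $\gamma_l$ is represented by test curves of the Stein factorization of $Z\xrightarrow{p_l}X\to X_0$. Applying (F1) and summing over $l$, we find
\[
(\nu-\mu)D\cdot\gamma\leq(p_i^*A+p_j^*B)\cdot\gamma+\mu\kappa .
\]
We conclude by Lemma~\ref{fixed}.
\end{proof}

\subsection{Two dimension counts}
In this subsection $m$ is large and divisible, and $\sim$ denotes asymptotic equivalence as $m\to\infty$. Let $y\in Y_c$ be very general. On the blow-up of $y$, the divisor $M$ minus the exceptional divisor is ample. So is its pullback to the blow-up of $Z_c/G_1$ along the fiber over $y$. By Serre vanishing, the maps
\begin{equation}\label{jets}
H^0(Y,mM)\to\cO_Y/\fm_y^m,\qquad H^0(X,mM)\to\cO_X/\fm_x^m\oplus\cO_X/\fm_{x'}^m
\end{equation}
are surjective for $(x,x')\in\Gamma$ over $y$.

\begin{lem}\label{separation}
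We have $\kappa\leq C\,(P_i+M)\cdot\gamma$.
\end{lem}
\begin{proof}
Put $\delta=1/(2N+2)$, and choose an integer $\eta=\eta(n,N)$ with $(1+\delta^n)\eta^n>(\eta+2)^n$. By \eqref{jets}, some subspace $U\subset H^0(X,mM)$ maps isomorphically onto $\cO_X/\fm_x^m\oplus\cO_X/\fm_{x'}^{\delta m}$ at one point $(x,x')\in\Gamma$, and hence at a general one. Restricting to $\{x\}\times X$, we see that no nonzero $\phi\in H^0(\eta mP)\otimes U$ has both $\ord_\Delta\phi\geq m$ and $\ord_\Gamma\phi\geq\delta m$.

This space has dimension $\sim(1+\delta^n)\eta^nP^nm^{2n}/(n!)^2$. By Lemma~\ref{count}(2) and \eqref{degrees}, the condition $\ord_\Delta\phi\geq m$ has codimension at most $(1+o(1))(\eta+2)^nP^nm^{2n}/(n!)^2$. So there is $\phi$ with $\ord_\Delta\phi\geq m$ and $\ord_\Gamma\phi<\delta m$. For this section, Lemma~\ref{orders} gives $\kappa\leq2N(\eta P_i+M)\cdot\gamma$.
\end{proof}

\begin{lem}\label{comparable}
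We have $P_j\preceq CP_i$ and $P_i\preceq CP_j$.
\end{lem}
\begin{proof}
We first construct many sections with independent leading terms along $\Gamma$. Filter
\[
W=H^0(X,mP)\otimes H^0(Y,mM)
\]
by the subspaces $W_k$ of sections vanishing to order $\geq k$ along the graph of $f$. The first surjection in \eqref{jets} shows, as in the previous proof, that
\[
\dim W/W_m\geq\binom{m+n-1}{n}h^0(mP)\sim\frac{P^nm^{2n}}{(n!)^2}.
\]
Leading terms embed $W_k/W_{k+1}$ in the space of sections of
\[
f^*S^k\Omega_Y(mP+mM)\subset S^k\Omega_X(mP+mM).
\]
Let $\rho_k$ be the rank of the subsheaf they generate. For $k<m$, Lemma~\ref{count}(1) gives $\dim W_k/W_{k+1}\leq\rho_k(3m+q_0)^nP^n/n!$. Hence
\[
r:=\sum_{k<m}\rho_k\geq(1-o(1))\frac{m^n}{3^nn!}.
\]
For each $k<m$ choose $\rho_k$ elements of $W_k$ whose terms of order $k$ are independent over $\bC(X)$. Let $g_1,\dots,g_r$ be their pullbacks to $X\times X$. Near a general point of $\Gamma$, the map $\mathrm{id}\times f$ is \'etale and $\Gamma$ is the preimage of the graph of $f$. So the leading terms of the $g_a$ along $\Gamma$ are independent over $\bC(\Gamma)$.

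Put $v=\Gamma\cdot(P\boxtimes P)^n$. The variety $\Gamma$ maps birationally to its image in $X_P\times X_P$. By Serre vanishing, there is a subspace $\Sigma\subset H^0(mP\boxtimes mP)$ of dimension $\sim vm^n/n!$ on which restriction to $\Gamma$ is injective. If $\psi_1,\dots,\psi_r\in\Sigma$ are not all zero, then
\[
\phi=\sum_a\psi_ag_a\in H^0\big(2mP\boxtimes m(P+M)\big)
\]
has $\ord_\Gamma\phi<m$, by the independence of the leading terms. Lemma~\ref{orders} and \eqref{basic} then give $\ord_\Delta\phi<(8N+1)m$. By Lemma~\ref{count}(2),
\[
r\dim\Sigma\leq(1+o(1))\frac{(8N+1)^n(8N+5)^n}{(n!)^2}P^nm^{2n}.
\]
Letting $m\to\infty$, we obtain $v\leq CP^n$. Since $\deg(Z/\Gamma)\leq\deg(Z/X)$, this implies $(P_i+P_j)^n\leq CP_i^n=CP_j^n$. Now apply (F2).
\end{proof}

\subsection{Constructing the fibration}

\begin{proof}[Proof of Proposition~\ref{seshadri}]
Consider the graph on the set of maps $p_l$ whose edges are the $G$-translates of $\{p_i,p_j\}$. It is connected, because $G$ acts primitively. Pulling back by elements of $G$, we see that Lemma~\ref{comparable} holds for every edge. Hence $P_i\preceq CP_l$ for all $l$. By \eqref{basic},
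\[
P_i\cdot\gamma\leq C\sum_lP_l\cdot\gamma_l\leq C\,M\cdot\gamma\leq Cs\kappa .
\]
Lemma~\ref{separation} now gives $\kappa\leq Cs\kappa$, that is, $s\geq1/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{step1}]
Take $m_0$ as in (F4). The norms $\prod_{\sigma\in G_1}\sigma^*\phi$, for $\phi\in H^0(m_0K_Z)$, separate general $G_1$-orbits. So they map $X_0$ birationally onto a projective variety $\overline X$, with hyperplane class $H$. On a resolution of $Z\dashrightarrow\overline X$, the divisor $m_0|G_1|Q-H$ is $\bQ$-linearly equivalent to an effective one. As $H$ and $Q$ are nef, $H^r\cdot W\leq(m_0N)^rQ^r\cdot W$ for every $r$-dimensional subvariety $W$ not contained in that divisor.

By Proposition~\ref{seshadri} and (F3), the subvarieties $W\subset Y_c$ of dimension $r\geq1$ with $Q^r\cdot W\leq C$ have dense union. Lift them to $Z$, map them to $\overline X$ and cut with hyperplanes. We obtain curves of degree $\leq C$ with dense union in $\overline X$, and Lemma~\ref{chains} finishes the proof.
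\end{proof}

\section{Fibrations of general type}\label{sec:fib}

\begin{thm}\label{step2}
Let $X_0$ be a $K$-trivial $n$-fold, with a fibration $X_0\dashrightarrow T$ whose generic fiber $F$ is of general type and has canonical volume $\leq v$. Then $X_0$ has a fibration of complexity $\leq C(n,v)$ whose fibers have dimension greater than $\dim F$.
\end{thm}

Note that $\dim T\geq1$, since $X_0$ is not of general type. We will show that $-K_T$ controls the variation of the fibers, and then run a minimal model program on $T$.

\subsection{Direct images}
We first recall the structure of direct images of pluricanonical bundles. Stable varieties of given dimension and volume have a proper Deligne--Mumford moduli stack with projective coarse space (\cite{HMX,Kol}). Some finite cover of this space carries a stable family. By (F4), only finitely many such stacks are relevant. So there is $m=m(n,v)$ with the following properties, for $j\in\{m,2m\}$ and any pullback $g:\cX\to S$ of one of these families.
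\begin{itemize}
\item The divisor $mK_{\cX/S}$ is Cartier, and embeds each fiber as an intersection of quadrics.
\item The sheaf $\cE_j^\dagger=g_*\cO(jK_{\cX/S})$ is locally free of rank $r_j\leq C$ and commutes with base change. It is nef by \cite{Fuj}.
\end{itemize}

Replace $T$ by a smooth projective model on which the map to the coarse space is a morphism, and such that no divisor of $X_0$ maps into a subset of codimension $\geq2$. Normalizing $T$ in a suitable finite extension of $\bC(T)$, we get a finite cover $\tau:S\to T$ and a family $g:\cX\to S$ as above, whose generic fiber is the canonical model of $F\otimes\bC(S)$. After blowing up $T$, the cover $\tau$ is \'etale outside a simple normal crossing divisor $D$. Let $X\to X_0$ be a resolution with a morphism $\pi:X\to T$, and put
\[
\cE_j=\pi_*\cO(jK_{X/T}),\qquad\Lambda=c_1(\cE_m)+c_1(\cE_{2m}).
\]

\begin{lem}\label{almostnef}
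Away from a subset of codimension $\geq2$ of $S$, we have
\begin{equation}\label{inclusions}
\cE_j^\dagger\subset\tau^*\cE_j\subset\cE_j^\dagger(j\tau^*D).
\end{equation}
Consequently $\Lambda\sim_\bQ\Lambda^++\Theta$, where $\Lambda^+$ is nef and $0\leq\Theta\leq CD$.
\end{lem}
\begin{proof}
Over a codimension one point of $S$, the special fiber of $\cX$ is Cartier and forms an lc pair with $\cX$, and the generic fiber is canonical. So $\cX$ is canonical there, and $\cE_j^\dagger$ can be computed on a resolution of $X\times_TS$. The first inclusion is then Viehweg's base change lemma \cite[Lemma 3.2]{Vie}. The second is given by pulling back pluricanonical forms, since $K_{S/T}\leq\tau^*D$. Take determinants, push forward by $\tau$ and divide by $\deg\tau$. The pushforward of a nef divisor by a finite morphism onto a smooth variety is nef, which gives the last claim.
\end{proof}

\subsection{A Wronskian estimate}
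Let $c$ be a test curve of $X_0$, regarded as a curve in $X$. Then $\Omega_X|_c$ is nef and $K_X\cdot c=0$. By the choice of $T$, the image of a general $c$ avoids any given subset of codimension $\geq2$ of $T$.

\begin{lem}\label{wronskian}
We have $-K_T\cdot c>0$ and $\Lambda\cdot c\leq C\,(-K_T\cdot c)$.
\end{lem}
\begin{proof}
Note that $-K_T\cdot c=K_{X/T}\cdot c$. Let $W$ be a resolution of $\cX$ dominating $X$, and let $c_W$ be the preimage of $c$. The bundle $mK_{\cX/S}$ is a quotient of $g^*\cE_m^\dagger$. So it is nef, and by \eqref{inclusions} its pullback to $W$ is contained in that of $mK_{X/T}$ near $c_W$. The class of $c_W$ is the $(n-1)$-st power of a nef and big divisor, and $K_{\cX/S}\not\equiv0$. By (F2) we get $K_{X/T}\cdot c_W\geq K_{\cX/S}\cdot c_W>0$.

Let $\cF=\ker d\pi\subset T_X$. It is a subbundle near $c$. The bundle $\cF^\vee|_c$ is a quotient of $\Omega_X|_c$, so it is nef. Its degree is at most $K_{X/T}\cdot c$, since the conormal sheaf of $\cF$ contains $\pi^*\Omega_T$.

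Near $c$, let $J$ be the bundle of $(r_j-1)$-jets of sections of $jK_{X/T}$ along the leaves of $\cF$. It is filtered with graded pieces $S^a\cF^\vee(jK_{X/T})$, for $a<r_j$. Functions on $T$ are constant on the leaves, so taking jets defines an $\cO_X$-linear map $\pi^*\cE_j\to J$. This map is injective, because $r$ linearly independent holomorphic functions on a connected manifold have independent $(r-1)$-jets at a general point. By (F1) we conclude that $c_1(\cE_j)\cdot c\leq r_j(r_j+j)K_{X/T}\cdot c$.
\end{proof}

\subsection{Enlarging the fibers}

\begin{proof}[Proof of Theorem~\ref{step2}]
By Lemmas~\ref{almostnef} and~\ref{wronskian}, there is a rational $\epsilon=\epsilon(n,v)>0$ such that $\epsilon\Theta\leq\frac12D$ and $K_T+\epsilon\Lambda$ is not pseudoeffective. Choose an ample $\bQ$-divisor $A$ so small that $K_T+\epsilon\Lambda+A$ is not pseudoeffective either. Since $\epsilon\Lambda^++A$ is ample, there is an effective $B\sim_\bQ\epsilon\Lambda+A$ with simple normal crossing support and coefficients $\leq\frac12$.

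By \cite{BCHM}, a $(K_T+B)$-minimal model program ends with a Mori fiber space $T_1\to T'$. Its generic fiber $T_0$ is a $\frac12$-lc Fano variety over $\bC(T')$, of dimension $t\geq1$. By (F5) it carries a very ample divisor $h=-m_1K_{T_0}$ with $h^t\leq C$. As $-(K_{T_0}+B)$ is ample, the divisor on $T_0$ induced by $\Lambda$ has $h$-degree $\leq C$.

Let $F'$ be a smooth model of the generic fiber of $X\dashrightarrow T'$, with a morphism $\pi':F'\to T_0$. We have $\dim F'=\dim F+t$, and it remains to bound $\bd(F')$. By (F6), the sheaves
\[
\cG_j=\pi'_*\cO\big(j(K_{F'}+(t+1)h)\big)
\]
are globally generated. The map $T_1\dashrightarrow T$ contracts no divisor, so $c_1(\cG_j)=c_1(\cE_j)+jr_j(K_{T_0}+(t+1)h)$. Thus $\cG_m$ and $\cG_{2m}$ have nonnegative degrees with bounded sum.

Choose $r=r_m$ sections of $\cG_m$ which form a basis at the generic point of $T_0$. They map $F'$ birationally onto a subvariety $\overline F\subset T_0\times\bP^{r-1}$. Over the generic point of $T_0$, this subvariety is cut out by the quadrics in the kernel of the multiplication map $S^2(\cO_{T_0}^{\oplus r})\to\cG_{2m}$. Let $\cI$ be the image of this map. Since $\cG_{2m}/\cI$ is globally generated, $\deg\cI\leq\deg\cG_{2m}\leq C$. Hence $\det\cI\subset\cO(Ch)$ by (F7).

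By Cramer's rule, the kernel is generically spanned by quadrics with coefficients in $H^0(\det\cI)$. Therefore $\overline F$ is an irreducible component of the base locus of a subsystem of $|\cO(Ch)\boxtimes\cO(2)|$. By B\'ezout's theorem, its degree for this very ample bundle is bounded.
\end{proof}

Applying Theorem~\ref{step2} at most $n$ times, we obtain:

\begin{cor}\label{iterate}
A $K$-trivial $n$-fold with a fibration of complexity $\leq b$ has a fibration of complexity $\leq C(n,b)$ whose generic fiber is not of general type.
\end{cor}

\section{Picard number one}\label{sec:rank1}

\subsection{Uniruled quotients}
When the Galois closure has Kodaira dimension zero, the following replaces Theorem~\ref{step1}.

\begin{lem}\label{galois}
Let $Z$ be a projective $n$-fold with canonical singularities and $IK_Z\sim0$. Let $G$ be a group of order $N$ acting faithfully on $Z$, with $Z/G$ uniruled. Then for every subgroup $G_1\subset G$, the variety $Z/G_1$ has a fibration of complexity $\leq C(n,I,N)$.
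\end{lem}
\begin{proof}
The divisor $K_Z$ is the pullback of $K_{Z/G}+B$, for a klt pair $(Z/G,B)$. Each log discrepancy of this pair is a log discrepancy of $Z$ divided by a ramification index $e\leq N$. Let $(Y,B_Y)$ be a $\bQ$-factorial crepant model extracting exactly the exceptional divisors of log discrepancy $<1$ (\cite[Corollary 1.4.3]{BCHM}). Then $Y$ is canonical, the nonzero coefficients of $B_Y$ are at least $1/(IN)$, and $B_Y$ contains every divisor of $Y$ that ramifies in $\bC(Z)$.

As $Y$ is canonical and uniruled, a $K_Y$-minimal model program ends with a Mori fiber space over some $T'$. Its generic fiber $T_0$ is a canonical Fano variety, of dimension $t\geq1$. Take $h$ as in (F5). On $T_0$ we have $B_Y\equiv-K_{T_0}$. So the normalization $W\to T_0$ in $\bC(Z/G_1)$ has a branch divisor of bounded degree, and $K_W\preceq Ch$ by (F7). On a resolution $W'$ of $W$, the divisor $K_{W'}+(t+2)h$ thus has bounded volume. It defines a birational map by (F6). Hence the Stein factorization of $Z/G_1\dashrightarrow T'$ has bounded complexity.
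\end{proof}

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmB}}

\begin{lem}\label{rank1}
Let $X$ be a $K$-trivial $n$-fold of Picard number one. Then:
\begin{enumerate}[{\rm (1)}]
\item Every fibration $X\dashrightarrow T$ with $\dim T>0$ has generic fiber of general type.
\item Every finite Galois cover of $X$ that ramifies in codimension one is of general type.
\item If $X$ has a fibration of complexity $\leq b$, then it has an ample Weil divisor of volume $\leq C(n,b)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu:\widetilde X\to X$ be a resolution. The class $K_{\widetilde X}$ is a combination of all the exceptional divisors with positive coefficients. Therefore:
\begin{equation}\label{big}
\text{if $D\geq0$ and $\mu_*D$ is big, then $K_{\widetilde X}+\epsilon D$ is big for all $\epsilon>0$.}
\end{equation}
This holds for any Picard number. In our case $\mu_*D$ is big as soon as it is nonzero.

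For (1), take for $D$ the pullback of a hyperplane section of $T$, and restrict to the generic fiber. For (2), take the strict transform of a component of the branch divisor. If $p:Z\to\widetilde X$ is a smooth model of the cover, then its ramification divisor contains every component of $p^*D$. So $K_Z\succeq p^*(K_{\widetilde X}+\epsilon D)$ for small $\epsilon$.

For (3), the fibration of Corollary~\ref{iterate} has a point as its base, by (1). So $\bd(X)\leq C$, and Lemma~\ref{divisor} applies.
\end{proof}

A birational automorphism of such an $X$ is an isomorphism in codimension one. It preserves the ample ray, so it is biregular.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Part (2) follows from Lemma~\ref{rank1} and Theorem~\ref{step2}. For (1) we may assume that the map is indecomposable. If $L^n$ is large, then its Galois closure is not of general type, by Theorem~\ref{step1} and Lemma~\ref{rank1}(3). By Lemma~\ref{rank1}(2) and purity, the Galois closure is \'etale over $X$, hence equal to $X$. So the map is the quotient by a group of automorphisms.
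\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $X\dashrightarrow\bP^n$ have degree $\leq d$, and let $\widehat X$ be the universal cover of $X$. Consider the intermediate fields of the form $\bC(\widehat X/\Pi)$, where $\Pi$ is a group of biholomorphisms of $\widehat X$ containing $\pi_1(X)$ with finite index. Choose a minimal one, and put $X'=\widehat X/\Pi$. Then $X'=X_1/G$ for a finite group $G$, where $X_1=X$ in case (1) and $X_1$ is isogenous to $X$ in case (2). Thus $X'$ is $\bQ$-factorial of Picard number one.

In case (2), every nontrivial element of $G$ has age $>1$ at its fixed points. Indeed, its linear part $\sigma$ preserves the polarization. So $\sigma+\sigma^{-1}$ is fixed by the Rosati involution, hence is a rational number. If $\sigma=-1$, the age is $n/2$. If $\sigma\neq\pm1$, the eigenvalues lie in a set $\{\zeta,\bar\zeta\}$. Both occur, since otherwise $X$ would be isogenous to a power of an elliptic curve. As $n\geq3$, the age is again $>1$.

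In case (1), suppose that some nontrivial element has age $<1$ at a fixed point. Then $X/G$ is uniruled by \cite{KL}, and we conclude by Lemmas~\ref{galois} and~\ref{rank1}(3).

So in both cases we may assume that all these ages exceed $1$. By the Reid--Tai criterion $X'$ is $K$-trivial. In particular it is not rational, so $X'\dashrightarrow\bP^n$ factors through an indecomposable map $X'\dashrightarrow Y$. Let $Z\to X'$ be the normalization of $X'$ in the Galois closure of this map.

We claim that $Z\to X'$ ramifies in codimension one. Otherwise, by purity, $Z=\widehat X/\Pi'$ for a subgroup $\Pi'\subset\Pi$ of finite index. Then $Z$ is again $K$-trivial of Picard number one, so the Galois group of $Z$ over $Y$ acts biregularly. Its elements lift to the universal cover of the smooth locus of $Z$, which is the complement in $\widehat X$ of a subset of codimension $\geq2$. The lifts extend to $\widehat X$, by normalization in case (1) and by Hartogs' theorem in case (2). They form a group $\Pi''\supset\Pi$ with $\widehat X/\Pi''$ birational to $Y$. This contradicts the minimality of $X'$, and proves the claim.

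By Lemma~\ref{rank1}(2), $Z$ is of general type. By Theorem~\ref{step1} and Lemma~\ref{rank1}(3), $X'$ has an ample Weil divisor of bounded volume. Its pullback to $X$ is numerically a positive integer multiple of $L$, so $L^n\leq C$. The last assertion of the theorem follows from \cite{KM}.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{corD}]
Part (2) is contained in Theorem~\ref{thmA}. An automorphism of finite order of a $K3$ surface with age $1$ at a fixed point is symplectic. It therefore acts trivially on the transcendental lattice and nontrivially on the Picard group, which is impossible in Picard number one. This gives (1).

In (3) we have $\Pic(X)=\bZ\cdot L$, and an automorphism acts by $\pm1$ on $L^\perp\subset H^2(X,\bZ)$. Let $q$ be the Beauville--Bogomolov form. The sign $-1$ forces $q(L)$ to divide $2q(L,x)$ for all $x\in H^2(X,\bZ)$, which bounds $q(L)$. So in large degree every automorphism acts trivially on $H^2$. It is then symplectic, and its age at a fixed point is half the codimension of the fixed locus there.

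Such automorphisms deform with $X$ by \cite{HT}, and they are classified. Only the identity occurs for $K3^{[k]}$ and $\mathrm{OG}10$ (\cite{Bea,MW}). For $\mathrm{OG}6$ the nontrivial ones have fixed loci of dimension $\leq2$ (\cite{MW}). For $\Kum_k$ they are induced by maps $x\mapsto\pm x+a$ of the abelian surface (\cite{BNS}), and fixed components of codimension two occur only for $k\leq3$ (\cite{BGMM}). So Theorem~\ref{thmA} applies.
\end{proof}

\begin{rem}\label{kum3}
Let $X$ be a projective manifold of type $\Kum_3$. Floccari \cite{Flo} constructs a rational map of degree $2^5$ from $X$ onto a manifold $X'$ of type $K3^{[3]}$. The transcendental lattice of $X'$ has rank $\leq6$. So $\Pic(X')$ has rank $\geq17$, and its discriminant group needs at most $7$ generators. By \cite[Corollary 1.13.5]{Nik} it contains a hyperbolic plane, hence a class of square $2$. Such $X'$ are birationally bounded by \cite{Cha}. Therefore $\irr(X)$ is bounded independently of the polarization, and Theorem~\ref{thmA}(1) fails without the hypothesis on ages. The same mechanism is at work for abelian surfaces, where $-1$ has age $1$.
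\end{rem}

\section{Surfaces and threefolds}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $X\dashrightarrow\bP^n$ have degree $\leq d$, where $n\in\{2,3\}$. Choose an intermediate field which is minimal among the non-uniruled ones. By the minimal model program and abundance, it is the function field of a $K$-trivial variety $X'$. Let $I$ be the order of $K_{X'}$, and let $X''\to X'$ be the associated cyclic cover. Since $K_X\sim0$, the map $X\dashrightarrow X'$ factors through $X''$. In particular $I\leq d$. It suffices to bound $\bd(X')$ or $\bd(X'')$.

The map $X'\dashrightarrow\bP^n$ factors through an indecomposable map $X'\dashrightarrow Y$, and $Y$ is uniruled. Let $Z$ be its Galois closure, with groups $G_1\subset G$ as in section~\ref{sec:maps}.

If $Z$ is of general type, Theorem~\ref{step1} applies. If $Z$ has Kodaira dimension zero, then a $G$-equivariant minimal model satisfies $IK_Z\sim0$, and Lemma~\ref{galois} applies. In both cases Corollary~\ref{iterate} gives a fibration of $X'$ of bounded complexity, whose fiber is not of general type. If its base is a point, we are done. In the remaining case, the Iitaka fibration $Z\dashrightarrow V$ has $0<\dim V<n$, and it induces a fibration $X'\dashrightarrow V/G_1$. So we may assume that $X'$ has a fibration, over a base of positive dimension, whose fiber is not of general type.

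\smallskip
\emph{Threefolds.} By \eqref{big}, a very ample divisor on the base gives a nonzero movable divisor on $X'$ which is not big. Pull it back to $X''$. By log abundance \cite{KMM}, some minimal model $X^*$ of $X''$ has a morphism with connected fibers onto a curve or a surface. The general fiber is an elliptic curve, an abelian surface or a $K3$ surface.

The variety $X^*$ is terminal, and its volume form pulls back to that of $X$. Hence $X\dashrightarrow X^*$ contracts no divisor. As $X$ is simply connected, this map lifts to every finite cover of $X^*$ which is \'etale in codimension one. So these covers have no nonzero reflexive forms of degree $1$ or $2$. This says that $X^*$ is an irreducible Calabi--Yau variety. By \cite[Theorem A]{EFGMS}, irreducible Calabi--Yau threefolds fibered in abelian varieties or in $K3$ surfaces are birationally bounded. Thus $\bd(X'')\leq C$.

\smallskip
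\emph{Surfaces.} Enriques surfaces are birationally bounded. So we may assume that $X'$ is a $K3$ surface with a genus one fibration, with fiber $E$. We claim that there is a divisor $H$ with $0<H\cdot E\leq C$. This is clear when the fibration has bounded complexity.

Otherwise $Z$ has Kodaira dimension one, and the rational surface $Y$ has a fibration over $V/G$ in curves of genus $\leq1$. In genus zero there is a section. In genus one, the relatively minimal model is a Halphen surface of some index $e$, so it has an $e$-section and a fiber of multiplicity $e$. The fibration $X'\to V/G_1$ has no multiple fibers, so it has local analytic sections everywhere. Mapping one of them to $Y$ shows that $e$ divides a ramification index of $V/G_1\to V/G$. Hence $e\leq d$. In either case, the pullback of the multisection to $X'$ proves the claim.

Adding a multiple of $E$ to $H$, we arrange that $0<H^2\leq2H\cdot E$. After reflections in $(-2)$-curves, $H$ is nef. Then $|3H|$ is birational, and $\bd(X')\leq9H^2\leq C$.
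\end{proof}

\section{Final questions and comments}\label{sec:questions}

In the proofs of Theorems~\ref{thmA} and~\ref{thmC}, the only property of $\bP^n$ that we used is that it is uniruled. Both statements therefore hold for varieties admitting a dominant rational map of degree $\leq d$ to any uniruled variety.

Stapleton \cite{Sta} conjectures that $\irr(S_g)$ has the order of $\sqrt g$. Our results do not settle this, and one can ask more generally:

\begin{QU}
What is the optimal dependence on $d$ of the constant $C(n,d)$ in Theorem~\ref{thmA}?
\end{QU}

The cover in Theorem~\ref{thmC} is branched along divisors that become exceptional on $X$, and we do not control their degrees. This is a finiteness problem for birational contractions, of the kind addressed by the Morrison--Kawamata cone conjecture.

\begin{QU}
Are the Calabi--Yau threefolds with $\irr\leq d$ themselves birationally bounded?
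\end{QU}

Finally, Theorems~\ref{step1} and~\ref{step2} hold for any dimension and any Picard number. What they leave untreated are fibrations whose fibers are not of general type.

\begin{QU}
Does Theorem~\ref{thmC} hold for Calabi--Yau and hyperk\"ahler manifolds of every fixed dimension?
\end{QU}

\end{document}
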